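\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\dG}{d\Gamma}

\title{Derivation of the Time Dependent Gross-Pitaevskii Equation
for Fermion Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the Gross-Pitaevskii equation for a condensate whose bosons are
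bound pairs of fermions, starting from the Schr\"odinger equation of $2N$
fermions in three dimensions. The pairs may be excited, break up and exchange
their constituents. Opposite spins interact through any smooth, radial and
compactly supported potential with a bound state. We assume a stability
condition, which we verify whenever the repulsion between equal spins is strong
enough. We prove that condensation of pairs persists for all times. The coupling
constant of the limiting equation is $4\pi\fa$, where $\fa$ is the pair-pair
scattering length given by the four-body problem. Previous rigorous derivations
start from the BCS approximation, in which this quantity does not appear.
\end{abstract}

\noindent\textbf{MSC class:} 35Q55, 81V70, 81U10\\
\textbf{Keywords:} Gross-Pitaevskii, composite bosons, BCS-BEC crossover

\section{Introduction}

We study the time evolution of a dilute gas of $N$ fermion pairs. Let $\cH_n$ be
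the space of functions in $L^2(\R^{6n})$ which are antisymmetric in the positions
$x_1,\dots,x_n$ of the spin-up particles and in the positions $y_1,\dots,y_n$ of
the spin-down particles. On $\cH_n$ we consider
\[
H=-\sum_{i}(\Delta_{x_i}+\Delta_{y_i})+\sum_{i,j}V(x_i-y_j)
 +\sum_{i<j}\big(U(x_i-x_j)+U(y_i-y_j)\big).
\]
Suppose that $-2\Delta+V$ has lowest eigenvalue $-E<0$, with normalized
eigenfunction $\eta>0$. Two fermions of opposite spin can then form a molecule.
We measure the energy from that of $n$ separate molecules at rest and put
$K=H+nE$.

The potentials do not depend on $N$. The Gross-Pitaevskii regime is obtained by
spreading $N$ pairs over a region of diameter $N$ and observing them on the time
scale $N^2$. The energy $K$ is then of order $1/N$, and the dynamics is
\begin{equation}\label{schroe}
i\partial_t\Psi_t=N^2K\Psi_t,\qquad \Psi_t\in\cH_N .
\end{equation}
With $a_x$ and $c_y$ the annihilation operators for spin up and spin down, define
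for $f\in L^2(\R^3)$
\begin{equation}\label{beta}
\beta(f)=N^{-2}\iint \overline{f\Big(\frac{x+y}{2N}\Big)}\,\eta(x-y)\,c_ya_x\,dx\,dy .
\end{equation}
If $\|\varphi\|=1$, then $N\|\beta(\varphi)\Psi\|^2$ is the expected number of
pairs with internal state $\eta$ and center of mass state
$N^{-3/2}\varphi(\cdot/N)$. It is at most $N$ \cite{Yang}. Complete condensation
of pairs means that the counting functional
\[
\alpha(\Psi,\varphi)=1-\|\beta(\varphi)\Psi\|^2\ \geq 0
\]
tends to zero. We show that this property is preserved by \eqref{schroe} if the
condensate wave function solves
\begin{equation}\label{GP}
i\partial_t\varphi_t=-\tfrac12\Delta\varphi_t+4\pi\fa\,|\varphi_t|^2\varphi_t .
\end{equation}

Let us explain the coupling constant. Two pairs at rest are described, as long as
they are far apart, by
\begin{equation}\label{Phi}
\Phi=\eta(x_1-y_1)\eta(x_2-y_2)-\eta(x_1-y_2)\eta(x_2-y_1).
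\end{equation}
When they meet, they are deformed and may exchange constituents. No two-body
correlation function can describe this. Let $K^{(4)}$ be the operator $K$ for two
pairs, with the center of mass removed. The pair-pair scattering length is
defined by
\begin{equation}\label{a}
8\pi\fa=\inf_\xi\int_{\R^9}(\Phi-\xi)\,K^{(4)}(\Phi-\xi),
\end{equation}
where $\xi$ runs over real Schwartz functions of the relative positions with the
same antisymmetry as $\Phi$. The choice $\xi=0$ is the Born approximation. It
gives a strictly larger value unless $K^{(4)}\Phi=0$.

That tightly bound fermions form a Bose gas is the basis of the theory of the
BCS-BEC crossover \cite{NSR}. Pieri and Strinati \cite{PS} obtained a
Gross-Pitaevskii equation from the Bogoliubov-de Gennes equations. Petrov,
Salomon and Shlyapnikov \cite{PSS} solved the four-body problem for zero-range
interactions and found that the true coupling constant is much smaller than the
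one predicted in this way.

The rigorous results we know of all start from a quasi-free approximation.
Hainzl and Seiringer \cite{HSe} derived the Gross-Pitaevskii functional from the
BCS functional; see also \cite{FLS}. Br\"aunlich, Hainzl and Seiringer \cite{BHS}
included direct and exchange terms, under a stability condition. The closest
dynamical result is that of Hainzl and Schlein \cite{HSc}, who derived a time
dependent Gross-Pitaevskii equation from time dependent BCS theory. In these
works the coupling constant is an explicit integral involving the two-body bound
state.

Derivations from the many-body Schr\"odinger equation are available for
elementary bosons \cite{ESY,Pickl,BdOS,JLP}, including some potentials with an
attractive part \cite{JP} and three-body interactions \cite{TV}. To our
knowledge, there has been no such derivation for fermion pairs.

Our starting point is an idea of Jeblick, Leopold and Pickl \cite{JLP}, which
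goes back to \cite{Pickl}. They add to the counting functional a small term built
from the scattering state. Its commutator with the Hamiltonian replaces the
interaction by a softer one, which is then smeared out with the help of the
energy. We use correction terms that annihilate four fermions and create one
pair. Their commutators bring in the four-body operator $K^{(4)}$. The main new
difficulty is that $K$ is not a sum of nonnegative terms: the kinetic and the
potential energy are each of order $N$, while we need to control them up to order
$1/N$.

\section{Main result}

Fix $p>3$. Let $\la x\ra=(1+|x|^2)^{1/2}$, $w(x)=\la x\ra^{-p}$ and
\[
\cW=\sum_{i<j}\big(w(x_i-x_j)+w(y_i-y_j)\big).
\]

\begin{assumption}\label{ass}
\begin{enumerate}
\item[(A1)] $V\in C_c^\infty(\R^3,\R)$ is radial and $-2\Delta+V$ has a negative
eigenvalue.
\item[(A2)] $U\in C^\infty(\R^3,\R)$ is radial and $|\partial^\nu U|\leq C_\nu w$
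for all $\nu$.
\item[(A3)] There is $\delta>0$ such that $K\geq\delta\cW$ on $\cH_n$ for all $n$.
\end{enumerate}
\end{assumption}

Condition (A3) says that the pairs do not bind into larger clusters, even after
the interaction between equal spins has been lowered slightly. We denote the
rescaled densities by $\rho^\uparrow_\Psi(x)=N^2\|a_{Nx}\Psi\|^2$ and
$\rho^\downarrow_\Psi(x)=N^2\|c_{Nx}\Psi\|^2$. They have integral one for
normalized $\Psi\in\cH_N$.

\begin{theorem}\label{theo}
Assume (A1) and (A2).
\begin{enumerate}
\item[(a)] There is $C_*=C_*(V,p)$ such that (A3) holds whenever $U\geq C_*w$.
\item[(b)] Assume (A3). Then $0\leq\fa<\infty$. Let $\varphi_0\in H^1(\R^3)$ and
$\Psi_0=\Psi_{0,N}\in\cH_N$ be normalized, with
\begin{equation}\label{init}
\sup_N N\la\Psi_0,K\Psi_0\ra<\infty,\qquad
\lim_{N\to\infty}\alpha(\Psi_0,\varphi_0)=0 .
\end{equation}
Let $\Psi_t$ solve \eqref{schroe} and let $\varphi_t$ be the global $H^1$
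solution of \eqref{GP}. Then, for all $t\geq0$ and $\sigma\in\{\uparrow,\downarrow\}$,
\[
\lim_{N\to\infty}\alpha(\Psi_t,\varphi_t)=0,\qquad
\lim_{N\to\infty}\big\|\rho^\sigma_{\Psi_t}-|\varphi_t|^2\big\|_1=0 .
\]
\item[(c)] Assume (A3) and let $\varphi_0\in C_c^\infty(\R^3)$ be normalized. With
$\Omega$ the vacuum, the normalized multiple of $(\beta(\varphi_0)^*)^N\Omega$
satisfies \eqref{init}.
\end{enumerate}
\end{theorem}

\noindent\textbf{Remark:}
\begin{enumerate}
\item There is no smallness condition on $V$, and $V$ may have several bound
states. By (a), every such $V$ is covered for a suitable class of potentials $U$.
\item The energy of $\Psi_0$ need not match the Gross-Pitaevskii energy. The
states in (c) are number-projected BCS states and carry no pair-pair scattering
correlations. Their evolution is nevertheless governed by $\fa$.
\item We obtain no rate of convergence. We do not verify (A3) for $U=0$, and the
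zero-range model of \cite{PSS} is not covered. Nor do we prove condensation in
the ground state.
\end{enumerate}

\section{Organization of the proof}

It is convenient to locate a pair at one of its constituents.

\begin{definition}\label{defb}
Write $a(h)=\int h(x)a_x\,dx$, $c(h)=\int h(y)c_y\,dy$ and $\eta_x=\eta(\cdot-x)$.
Let $n_x=c(\eta_x)^*c(\eta_x)$ and
\[
b_x=c(\eta_x)a_x,\qquad e_x=(1-n_x)a_x,\qquad
\tilde b_y=c_ya(\eta_y),\qquad \tilde e_y=\big(1-a(\eta_y)^*a(\eta_y)\big)c_y .
\]
\end{definition}

The operator $n_x$ is a projector. Thus $b_x$ removes a spin-up particle together
with its partner, and $e_x$ removes one which has no partner. We have
\begin{equation}\label{split}
a_x=c(\eta_x)^*b_x+e_x,\qquad a_x^*a_x=b_x^*b_x+e_x^*e_x,\qquad
c_y^*c_y=\tilde b_y^*\tilde b_y+\tilde e_y^*\tilde e_y .
\end{equation}
The proof has the following steps.
\begin{enumerate}
\item Section \ref{secpre} collects estimates for Fermi fields. It also states
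the energy lemma, by which $K$ controls the number of unpaired particles and the
variation of $b_x$ in $x$.
\item In Section \ref{secmic} we show that a zero energy solution of the
four-body problem interacts with strength $\fa$.
\item In Section \ref{secpro} we state that $\beta$ satisfies \eqref{GP} in
operator norm on states of low energy, and we deduce the Theorem. In place of the
Gr\"onwall estimate of \cite{JLP} we use the uniqueness theorem of \cite{CHPS}.
\item Section \ref{rig} proves the operator equation and the energy lemma.
\end{enumerate}

\section{Preliminaries}\label{secpre}

\begin{notation}
\begin{enumerate}
\item We write $\psi_\uparrow=a$ and $\psi_\downarrow=c$. The particle number is
$\cN=\cN_\uparrow+\cN_\downarrow$, and $K=H+E\cN/2$ on the fermionic Fock space.
Scalar products are antilinear in the first entry.
\item $\cF_N=\bigoplus_{n\leq2N}\cH_n$, and $\Pi_M$ is the spectral projector of
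$NK$ on $\cF_N$ for the interval $[0,M]$, $M\geq1$.
\item $X\lesssim Y$ means $X\leq CY$ with $C$ independent of $N$. The constant may
depend on $M$ and on fixed test functions.
\item $\zeta\in C_c^\infty(\R^3)$ is radial, nonnegative, supported in the unit
ball and has integral one. We set $\zeta_R=R^{-3}\zeta(\cdot/R)$.
\item $A(\theta)=\iint\theta(x,y)c_ya_x$ and
$D(\theta)=\int\theta(x_1,y_1,x_2,y_2)\,c_{y_2}a_{x_2}c_{y_1}a_{x_1}$. A subscript
$z$, as in $A_z(\theta)$, means that all arguments of the kernel are shifted by
$-z$.
\item A \emph{local monomial} $O_z$ is a normal ordered product of fields,
integrated against a Schwartz kernel shifted in this way.
\end{enumerate}
\end{notation}

\begin{lemma}\label{fermi}
\begin{enumerate}
\item[(a)] $\|A(\theta)\Psi\|\leq\int\|\theta(x,\cdot)\|\,\|a_x\Psi\|\,dx
\leq\|\theta\|\,\|\cN_\uparrow^{1/2}\Psi\|$, and likewise with the spins
exchanged. Moreover $\|[A(\theta),A(\theta')^*]\|\leq3\|\theta\|\|\theta'\|$.
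If $\|\theta\|=1$, then $[A(\theta),A(\theta)^*]\geq1-\|\theta\|_{\rm op}^2\cN$,
where $\theta$ is regarded as an integral operator.
\item[(b)] If a local monomial $O_z$ contains an annihilator of spin $\sigma$,
then
\[
\|O_z\Xi\|\lesssim\int w(x-z)\|\psi_\sigma(x)\Xi\|\,dx .
\]
Consequently
\[
\int\|O_z\psi_\sigma(z)\Psi\|^2dz+\iint w(x-z)\|O_z\psi_\sigma(x)\Psi\|^2dx\,dz
\lesssim\la\Psi,\cW\Psi\ra .
\]
If $O_z$ contains two annihilators of equal spin, then
$\int\|O_z\Psi\|^2dz\lesssim\la\Psi,\cW\Psi\ra$.
\item[(c)] If the local monomial $G_z$ has kernel $\theta$ and consists of at most
three annihilators, then
\[
\|G_z^*\Xi\|^2\leq6\|\theta\|^2\|\Xi\|^2
+C_\theta\sum_\sigma\int w(x-z)\|\psi_\sigma(x)\Xi\|^2dx .
\]
\item[(d)] For $O=A$ ($k=2$) or $O=D$ ($k=4$),
\begin{equation}\label{comm}
[O(\theta),K]=O(K^{(k)}\theta)
+\sum_\sigma\int\psi_\sigma(z)^*\,O(v_{\sigma,z}\theta)\,\psi_\sigma(z)\,dz .
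\end{equation}
Here $K^{(k)}$ is the $k$-particle operator $K$, and $v_{\sigma,z}$ is the
potential which a particle of spin $\sigma$ at $z$ exerts on the $k$ particles.
\end{enumerate}
The constants in (b) and (c) are bounded by powers of Schwartz seminorms of the
kernels.
\end{lemma}

\begin{proof}
(a) Use $A(\theta)=\int c(\theta(x,\cdot))a_x\,dx$ and $\|c(h)\|=\|h\|$. The
commutator is the scalar product of the kernels minus two second quantized
one-body operators. Each of these one-body operators is a product of the
Hilbert-Schmidt operators given by the kernels. For fermions, $\|\dG(T)\|$ is at
most the trace norm of $T$.

(b) Expand the kernel in products of Hermite functions $h$. The coefficients
decay faster than any power of the indices, while $\sup|h|/w$ grows polynomially.
It therefore suffices to treat product kernels. Move the chosen annihilators to
the right and bound the other factors by their norms. The integrated bounds
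follow from Cauchy-Schwarz and $w*w\lesssim w$.

(c) Bring $G_zG_z^*$ into normal order. The full contractions are at most
$6\|\theta\|^2$. Every other term is a local monomial with at least one creator
and one annihilator. Its expectation is bounded as in (b), by moving one creator
to the left entry of the scalar product.

(d) follows from the anticommutation relations.
\end{proof}

Define $\beta'(f)=N^{-2}\int\overline{f(x/N)}\,b_x\,dx$. Part (a) gives, on
$\cF_N$,
\begin{equation}\label{betabounds}
\|\beta(f)\|,\ \|\beta'(f)\|\leq\sqrt2\|f\|,\qquad
\|\beta(f)-\beta'(f)\|\lesssim N^{-1}\|\nabla f\| .
\end{equation}
It also gives $\|[\beta(f),\beta(g)^*]\|\leq3\|f\|\|g\|/N$ on the full Fock space.

The next lemma is proved in Section \ref{secen}. It uses only (A1). Let $K^0$ be
the operator $K$ with $U=0$.

\begin{lemma}\label{energy}
There are $C_1,C_2$, depending only on $V$ and $p$, such that for all $n$ and all
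$\Psi\in\cH_n\cap H^1$
\[
\int\big(\|e_x\Psi\|^2+\|\tilde e_x\Psi\|^2\big)dx
+\iint_{|x-y|<1}\|(b_x-\tilde b_y)\Psi\|^2dx\,dy
\leq C_2\la\Psi,(K^0+C_1\cW)\Psi\ra .
\]
\end{lemma}

From now on we assume (A1)--(A3), except in Section \ref{secen} and in the proof
of Theorem \ref{theo}(a). We call an $N$-dependent family of vectors $\Xi_z$
\emph{small} if $\int\|\Xi_z\|^2dz\lesssim1/N$.

\begin{corollary}\label{cor}
Let $\Psi=\Pi_M\Psi$ and $\|\Psi\|\leq1$. Then $\la\Psi,\cW\Psi\ra\lesssim1/N$, and
$e_z\Psi$, $\tilde e_z\Psi$ and $(b_z-\tilde b_z)\Psi$ are small. For all
$s\in\R^3$,
\begin{equation}\label{transl}
\int\|(b_{z+s}-b_z)\Psi\|^2dz\leq CM\la s\ra^2/N .
\end{equation}
If $\theta\in\cS(\R^6)$ and $\iint\theta(x,y)\eta(x-y)\,dx\,dy=0$, then
$A_z(\theta)\Psi$ is small.
\end{corollary}

\begin{proof}
By (A2) and (A3), $\cW$ and $K^0+C_1\cW$ are bounded by $CK$. For $|s|\leq1$ write
$b_{z+s}-b_z=(b_{z+s}-\tilde b_y)-(b_z-\tilde b_y)$ and average over
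$|y-z-s/2|<1/2$. This gives \eqref{transl}, and larger $s$ follow by the triangle
inequality. The bound for $b_z-\tilde b_z$ follows by averaging
$(b_z-b_x)+(b_x-\tilde b_z)$ over $|x-z|<1$.

For the last claim insert \eqref{split} into $A_z(\theta)$ and bring the result
into normal order. We obtain three terms. The first is $\int m(x-z)b_x\,dx$ with
$m(x)=\int\theta(x,y)\eta(x-y)dy$. Applied to $\Psi$ it is small by
\eqref{transl}, since $\int m=0$. The second is a local monomial with two
spin-down annihilators. The third is $\int c(\theta(x-z,\cdot-z))e_x\,dx$. These
two are small by Lemma \ref{fermi}(b) and by the bound on $e_x\Psi$.
\end{proof}

\section{Microscopic structure of two pairs}\label{secmic}

\subsection{The scattering length}

We identify translation invariant functions of $(x_1,y_1,x_2,y_2)$ with functions
on $\R^9$ by setting $x_1=0$, and we write $s=x_2-x_1$. The bilinear pairing on
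$\R^9$ is $(\cdot,\cdot)$. Antisymmetry always refers to $x_1\leftrightarrow x_2$
and to $y_1\leftrightarrow y_2$. Let
\[
I=U(x_1-x_2)+U(y_1-y_2)+V(x_1-y_2)+V(x_2-y_1),\qquad
\eta\otimes\eta=\eta(x_1-y_1)\eta(x_2-y_2).
\]
Then $\theta_0:=K^{(4)}\Phi$ equals $I\,\eta\otimes\eta$ minus its image under
$y_1\leftrightarrow y_2$. The function $\eta$ is smooth and decays exponentially
with all its derivatives. Hence, for fixed $s$,
\begin{equation}\label{theta0}
\|I\,\eta\otimes\eta\|_{L^2(dy_1dy_2)}+\|\theta_0\|_{L^2(dy_1dy_2)}\lesssim w(s).
\end{equation}
For antisymmetric $\xi\in\cS(\R^9)$ let $q(\xi)=(\bar\xi,K^{(4)}\xi)$. Apply (A3)
with $n=2$ to $\xi$ times a slowly varying function of the center of mass. This
gives $q(\xi)\geq\delta\|w(s)^{1/2}\xi\|^2$, so that
$|(\theta_0,\xi)|\lesssim q(\xi)^{1/2}$. Therefore $\fa$ is finite and
\[
8\pi\fa=(\theta_0,\Phi)-\Sigma,\qquad
\Sigma=\sup_{\xi\ \rm real}\big(2(\theta_0,\xi)-q(\xi)\big)<\infty .
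\]

\subsection{Properties of the scattering state}

\begin{lemma}\label{scatt}
Let $\Lambda$ be antisymmetric with $K^{(4)}\Lambda=0$ in $\cS'(\R^9)$. Suppose
that $\Lambda-v(s)\Phi\in L^2(\R^9)$ for an even function $v\in L^2(w\,ds)$ with
$\|v(\cdot+h)-v\|\leq C\la h\ra$ for all $h$. Then there is a number $\lambda$
such that $v-\lambda\in L^2+L^6$ and
\[
(I\,\eta\otimes\eta,\Lambda)=4\pi\fa\,\lambda .
\]
\end{lemma}

\begin{proof}
The function $v-\zeta*v$ and all derivatives of $\zeta*v$ of positive order are in
$L^2$. By Sobolev's inequality, $\zeta*v=\lambda+v_1$ with $v_1\in L^6$. Thus
\[
\Lambda=\lambda\Phi+\Xi,\qquad \Xi=v_1\Phi+r,\qquad r\in L^2 .
\]
The product rule and \eqref{theta0} show that $K^{(4)}(v_1\Phi)\in L^2$. Hence
$K^{(4)}r\in L^2$, and $r\in H^2$. For even $k\in C_c^\infty(\R^3)$, integration
by parts gives
\[
q(k\Phi)=\int|k|^2\Phi\,\theta_0+2\int|\nabla k|^2\Phi^2\lesssim\|\nabla k\|^2,
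\]
because $w\in L^{3/2}$. Approximate $v_1$ by such $k$ in $\dot H^1$, and $r$ by
antisymmetric Schwartz functions in $H^1$. We obtain Schwartz functions $\Xi_l$
with $q(\Xi_l)$ bounded and $(\theta,\Xi_l)\to(\theta,\Xi)$, both for
$\theta\in\cS$ and for $\theta=\theta_0$. The latter uses $w\in L^{6/5}$.

Let $\xi_n$ be real with $2(\theta_0,\xi_n)-q(\xi_n)\geq\Sigma-\eps_n^2$, where
$\eps_n\to0$. Varying $\xi_n$ in the direction of a real $\xi$ yields
\[
|(\theta_0-K^{(4)}\xi_n,\xi)|\leq\eps_n\,q(\xi)^{1/2},
\]
and this extends to complex $\xi$. Since $q(\xi_n)$ is bounded, the choice
$\xi=\xi_n$ shows that $(\theta_0,\xi_n)\to\Sigma$. The choice $\xi=\Xi_l$ shows
that $(\theta_0-K^{(4)}\xi_n,\Xi)\to0$. Hence
\[
0=(K^{(4)}\xi_n,\Lambda)=\lambda(\xi_n,\theta_0)+(K^{(4)}\xi_n,\Xi)
\longrightarrow\lambda\Sigma+(\theta_0,\Xi).
\]
It follows that $(\theta_0,\Lambda)=8\pi\fa\lambda$. By antisymmetry,
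$(\theta_0,\Lambda)=2(I\,\eta\otimes\eta,\Lambda)$.
\end{proof}

\section{Proof of the Theorem}\label{secpro}

\subsection{The equation for the pair field}

Let $f\in C_c^\infty(\R^3)$ and $X=(x+y)/2$. By \eqref{comm},
\begin{equation}\label{S}
N^2[\beta(f),K]=\beta(-\tfrac12\Delta f)+S(f),\qquad
S(f)=\sum_\sigma\int\psi_\sigma(z)^*A(\theta_{\sigma,z})\psi_\sigma(z)\,dz,
\end{equation}
where
\[
\theta_{\uparrow,z}=\overline{f(X/N)}\,\eta(x-y)\big(U(x-z)+V(y-z)\big)
\]
and $\theta_{\downarrow,z}$ is obtained by exchanging $x$ and $y$.

\begin{lemma}\label{commbound}
On $\cF_N$ we have $\|S(f)\Psi\|^2\lesssim N\la\Psi,\cW\Psi\ra$. For every
$\chi\in C_c([0,\infty))$ and $f\in L^2$,
\begin{equation}\label{chi}
\lim_{N\to\infty}\|[\chi(NK),\beta(f)]\|=0\quad\text{on }\cF_N.
\end{equation}
\end{lemma}

\begin{proof}
We have $\|\theta_{\uparrow,z}(x,\cdot)\|\lesssim w(x-z)$. Lemma \ref{fermi}(a)
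and Cauchy-Schwarz give
\begin{equation}\label{CS}
\int|\la a_z\Psi',A(\theta_{\uparrow,z})a_z\Psi\ra|\,dz
\lesssim\|\cN^{1/2}\Psi'\|\,\|w\|_1^{1/2}\la\Psi,\cW\Psi\ra^{1/2}.
\end{equation}
The other spin is treated in the same way. This proves the first claim. Together
with (A3) it gives $\|[(1+NK)^{-1},\beta(f)]\|\lesssim1/N$ for $f\in C_c^\infty$.
Now approximate $\chi(NK)$ uniformly by polynomials in $(1+NK)^{-1}$, and use
\eqref{betabounds} to pass to $f\in L^2$.
\end{proof}

For $0<\eps<1$ let $\zeta_{\eps,x}=\zeta_\eps(\cdot-x)$ and
\[
Q_\eps(f)=\int\overline{f(x)}\;\beta(\zeta_{\eps^2,x})^*\,
\beta(\zeta_{\eps^2,x})\,\beta(\zeta_{\eps,x})\,dx .
\]
This is a smeared version of $\int\bar f|u|^2u$, with $u$ replaced by the pair
field. Our central estimate, proved in Section \ref{rig}, is the following.

\begin{proposition}\label{key}
For $f\in C_c^\infty(\R^3)$ and $M\geq1$,
\[
\limsup_{N\to\infty}\big\|\Pi_M\big(S(f)-4\pi\fa\,Q_\eps(f)\big)\Pi_M\big\|
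\leq C_{f,M}\,\eps^{1/2}.
\]
\end{proposition}

\subsection{Persistence of condensation}

We use the following result of Chen, Hainzl, Pavlovi\'c and Seiringer. It is
stated there for couplings $\pm1$; the form below follows by scaling, the case of
zero coupling being trivial.

\begin{theorem}[\cite{CHPS}]\label{chps}
Let $\mu_t$, $0\leq t\leq T$, be probability measures on the unit ball of
$L^2(\R^3)$ which are carried by a fixed ball of $H^1(\R^3)$. Suppose that
$\gamma_t^{(k)}=\int|u\ra\la u|^{\otimes k}d\mu_t(u)$, $k\geq1$, is a mild
solution of the Gross-Pitaevskii hierarchy associated with \eqref{GP}, for either
sign of the coupling. Then it is the only mild solution of this form with its
initial datum.
\end{theorem}

Let \eqref{init} hold, and let $[0,T]$ be an interval on which \eqref{GP} has a
solution in $C([0,T];H^1)$. The sign of $\fa$ will be settled afterwards.

\paragraph{Energy cutoff.}
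As in \cite{ESY}, we first restrict the energy. Let $0\leq\chi_1\leq1$ be
continuous, equal to one on $[0,M]$ and supported in $[0,2M]$. By \eqref{init},
\begin{equation}\label{cut}
\|(1-\chi_1(NK))\Psi_t\|^2\leq C/M
\end{equation}
with $C$ independent of $M$, $N$ and $t$. For $M$ large let $\Psi_t^M$ be the
normalized multiple of $\chi_1(NK)\Psi_t$. On $\cH_N$ we have
$0\leq\beta(\varphi_0)^*\beta(\varphi_0)\leq1$. Hence
$(1-\beta(\varphi_0)^*\beta(\varphi_0))\Psi_0\to0$, and \eqref{chi} gives
$\alpha(\Psi^M_0,\varphi_0)\to0$.

Let $\chi=\chi_2(NK)$, where $0\leq\chi_2\leq1$ is continuous, equal to one on
$[0,2M]$ and supported in $[0,3M]$. Let $P$ be a polynomial in finitely many
$\beta(f)$ and $\beta(f)^*$ with $f\in C_c^\infty$. Let $\tilde P$ be the same
polynomial with each $\beta(f)$ replaced by $\chi\beta(f)\chi$. By \eqref{chi},
$\|(P-\tilde P)\Psi_t^M\|\to0$ uniformly in $t$. By Lemma \ref{commbound},
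\[
N^2[\chi\beta(f)\chi,K]=\chi\big(\beta(-\tfrac12\Delta f)+S(f)\big)\chi
\]
is bounded uniformly in $N$. The functions $t\mapsto\la\Psi_t^M,\tilde
P\Psi_t^M\ra$ are therefore uniformly Lipschitz.

\paragraph{The limiting measure.}
By a diagonal argument and \eqref{betabounds}, every subsequence has a further
subsequence along which $\la\Psi^M_t,P\Psi^M_t\ra$ converges for all $P$ and $t$.
The operators $\beta(f)$, $\beta(g)^*$ are bounded and commute in the limit. As in
the construction of Wigner measures \cite{AN}, the limit is a positive functional
on a commutative algebra. Fix an orthonormal basis $f_l\in C_c^\infty$ of
$L^2(\R^3)$. By the spectral theorem, the limit is given by a probability measure
for the variables $z_l$ corresponding to $\beta(f_l)$.

Bessel's inequality gives, for every $L$, $\Xi$ and $h\in\R^3$,
\begin{align*}
\sum_{l\leq L}\|\beta'(f_l)\Xi\|^2&\leq\frac1N\int\|b_x\Xi\|^2dx
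\leq\frac1N\la\Xi,\cN_\uparrow\Xi\ra,\\
\sum_{l\leq L}\|\beta'(f_l(\cdot-h)-f_l)\Xi\|^2
&\leq\frac1N\int\|(b_{x+Nh}-b_x)\Xi\|^2dx .
\end{align*}
Take $\Xi=\chi P\Psi_t^M$ with $P$ arbitrary. The first inequality shows that
$\sum_l|z_l|^2\leq1$ almost surely. We thus obtain a measure $\mu_t$ for
$u=\sum_lz_lf_l$ on the unit ball of $L^2$, and $\beta(f)$ corresponds to
$\la f,u\ra$. The second inequality and \eqref{transl} show that
$\|u(\cdot+h)-u\|^2\leq CM|h|^2$ almost surely. Hence
\begin{equation}\label{H1}
\|\nabla u\|^2\leq CM\qquad\mu_t\text{-almost surely},
\end{equation}
with $C$ independent of $t$ and $T$.

\paragraph{The limiting equation.}
Apply the Leibniz rule to
\[
i\frac d{dt}\la\Psi_t^M,\tilde P\Psi_t^M\ra=N^2\la\Psi_t^M,[\tilde P,K]\Psi_t^M\ra
\]
and integrate in time. Proposition \ref{key} allows us to replace each
$\chi S(f)\chi$ by $4\pi\fa\,\chi Q_\eps(f)\chi$, and likewise for the adjoints,
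with an error $O(\eps^{1/2})$ in the limit. As $N\to\infty$, the operator
$Q_\eps(f)$ becomes $\int\bar f\,|\zeta_{\eps^2}*u|^2(\zeta_\eps*u)$. By
\eqref{H1} this tends to $\la f,|u|^2u\ra$ as $\eps\to0$, uniformly on the support
of $\mu_t$. We arrive at
\[
\int P\,d\mu_t-\int P\,d\mu_0=\int_0^t\!\int
dP(u)\big[-i(-\tfrac12\Delta u+4\pi\fa|u|^2u)\big]\,d\mu_\tau(u)\,d\tau,
\]
where $P$ is now regarded as a polynomial in the $\la f,u\ra$ and their
conjugates.

For $P=\prod_{j\leq k}\la g_j,u\ra\overline{\la g'_j,u\ra}$ this is the weak form
of the hierarchy. By \eqref{H1}, $|u|^2u$ is bounded in $L^2$. The identity
therefore extends to test functions in $H^2$, and to freely evolving ones. This
gives the mild form.

At $t=0$ we have $|\la\varphi_0,u\ra|=1$ almost surely, so that
$\gamma_0^{(k)}=|\varphi_0\ra\la\varphi_0|^{\otimes k}$. Theorem \ref{chps} yields
$\gamma_t^{(k)}=|\varphi_t\ra\la\varphi_t|^{\otimes k}$. As the subsequence was
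arbitrary, $\alpha(\Psi_t^M,\varphi_t)\to0$. By \eqref{cut},
$\limsup_N\alpha(\Psi_t,\varphi_t)\leq C/M$, and we let $M\to\infty$.

\paragraph{The densities.}
The operator with kernel $N^2\la b_{Nx'}\Psi_t,b_{Nx}\Psi_t\ra$ is nonnegative and
has trace at most one. Its expectation in $\varphi_t$ is
$\|\beta'(\varphi_t)\Psi_t\|^2$, which tends to one. Hence it converges to
$|\varphi_t\ra\la\varphi_t|$ in trace norm, and its density converges to
$|\varphi_t|^2$ in $L^1$. By \eqref{split} this density is bounded by
$\rho^\uparrow_{\Psi_t}$, which has integral one. Thus
$\rho^\uparrow_{\Psi_t}\to|\varphi_t|^2$ in $L^1$. The same argument applies to
the other spin.

\subsection{Stability, initial states and the sign of $\fa$}

\paragraph{Part (a).}
Lemma \ref{energy} implies $K^0\geq-C_1\cW$. So $C_*=C_1+1$ gives $K\geq\cW$.

\paragraph{Part (c).}
Write $N^{1/2}\beta(\varphi_0)=A=A(\theta)$. Then $\|\theta\|=1$, and
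$\|\theta\|_{\rm op}\lesssim N^{-3/2}$ by Schur's test. Let $\Xi_n$ be the
normalized multiple of $(A^*)^n\Omega$ and let $\kappa_n=\|A^*\Xi_{n-1}\|$. Since
$\|A\Xi_n\|\geq\la\Xi_{n-1},A\Xi_n\ra=\kappa_n$, Lemma \ref{fermi}(a) gives
$\kappa_{n+1}^2\geq\kappa_n^2+1-CN^{-2}$ for $n\leq N$. Hence
$\|A\Xi_N\|^2\geq\kappa_N^2\geq N(1-CN^{-2})$, and
$\alpha(\Xi_N,\varphi_0)\lesssim N^{-2}$.

The operator $[[K,A^*],A^*]$ contains only creators and commutes with $A^*$.
Therefore
\[
K(A^*)^N\Omega=\tfrac N2\big([K,A^*](A^*)^{N-1}\Omega+(A^*)^{N-1}[K,A^*]\Omega\big).
\]
Here $[K,A^*]\Omega=N^{-3/2}\beta(-\frac12\Delta\varphi_0)^*\Omega$. Take the
scalar product with $\Xi_N$ and use \eqref{S}, Lemma \ref{commbound} and (A3). This
gives
\[
N\la\Xi_N,K\Xi_N\ra\lesssim\|\beta(\Delta\varphi_0)\Xi_N\|+\|S(\varphi_0)\Xi_N\|
\lesssim1+\big(N\la\Xi_N,K\Xi_N\ra\big)^{1/2},
\]
so $N\la\Xi_N,K\Xi_N\ra$ is bounded.

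\paragraph{The sign of $\fa$.}
By part (c) and \eqref{H1}, every solution of \eqref{GP} with normalized initial
datum in $C_c^\infty$ is bounded in $H^1$ on its maximal interval of existence. If
$\fa<0$, scaling produces such a datum with negative energy, and the solution
blows up in finite time \cite{Glassey}. Hence $\fa\geq0$. (For elementary bosons,
compare \cite{Sei}.) All $H^1$ solutions are then global, so $T$ was arbitrary.
This completes the proof of Theorem \ref{theo}, given Proposition \ref{key} and
Lemma \ref{energy}.

\section{Rigorous estimates}\label{rig}

In Sections \ref{secamp}--\ref{secsmear} we fix $f\in C_c^\infty$, $M$, and
$N$-dependent unit vectors $\Psi,\Psi'$ in the range of $\Pi_M$. These vectors are
smooth. We write $f_z=f(z/N)$ and
\[
B_z=\int\zeta(x-z)b_x\,dx=A_z(\theta_B),\qquad \theta_B(x,y)=\zeta(x)\eta(x-y).
\]
We have $\int\|b_z\Psi'\|^2dz\leq2N$. By Corollary \ref{cor}, the family
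$f_zb_z\Psi'$ differs by a small family from each of
\begin{equation}\label{replace}
f_{z+h}b_{z+h}\Psi'\ \ (h\text{ bounded}),\qquad f_z\tilde b_z\Psi',\qquad f_zB_z\Psi' .
\end{equation}
Thus, if $\Xi_z$ is small, $\int\la f_zb_z\Psi',\Xi_z\ra dz$ is bounded, and the
replacements \eqref{replace} change it by $O(1/N)$.

\subsection{The correction terms}\label{secamp}

For $\theta\in\cS(\R^{12})$ put
\[
\Lambda_N(\theta)=\int\la f_zb_z\Psi',D_z(\theta)\Psi\ra\,dz .
\]
By Lemma \ref{fermi}(b), $D_z(\theta)\Psi$ is small. Hence $\Lambda_N$ is bounded
by a Schwartz seminorm, uniformly in $N$. We pass to a subsequence along which
$\Lambda_N\to\Lambda$ in $\cS'$. The limit is antisymmetric, and it is translation
invariant by \eqref{replace}. We regard it as a distribution on $\R^9$.

\begin{lemma}\label{zero}
$K^{(4)}\Lambda=0$.
\end{lemma}

\begin{proof}
Consider the correction term $T=\int\bar f_zB_z^*D_z(\theta)\,dz$. We have
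$\|\Pi_MT\Pi_M\|\lesssim1$ and $\|K\Pi_M\|\leq M/N$. Hence
\[
O(1/N)=\la\Psi',[T,K]\Psi\ra=\int\bar f_z\Big(\la B_z\Psi',[D_z(\theta),K]\Psi\ra
-\la[B_z,K]\Psi',D_z(\theta)\Psi\ra\Big)dz .
\]
Insert \eqref{comm} into both commutators. Let $x$ be the position of the
additional particle. By (A1) and (A2), the potential it exerts, multiplied by the
kernel $\theta$ or $\theta_B$ centered at $z$, is $w(x-z)$ times a kernel from a
bounded subset of $\cS$. Move $\psi_\sigma(x)^*$ to the other side of the scalar
product. Both sides then carry $\psi_\sigma(x)$ and a local monomial containing an
annihilator of spin $\sigma$. By Cauchy-Schwarz and Lemma \ref{fermi}(b), these
terms are $O(1/N)$.

Next, $\iint(K^{(2)}\theta_B)(x,y)\,\eta(x-y)\,dx\,dy=0$, since $K^{(2)}$
annihilates $\eta(x-y)$. So $A_z(K^{(2)}\theta_B)\Psi'$ is small by Corollary
\ref{cor}, and this term is $O(1/N)$ too. What remains is
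$\Lambda_N(K^{(4)}\theta)+O(1/N)$.
\end{proof}

\begin{lemma}\label{structure}
We have $w(s)^{1/2}\Lambda\in L^2(\R^9)$, and $\Lambda$ satisfies the hypotheses
of Lemma \ref{scatt} with $v(s)=\iint(\eta\otimes\eta)\,\Lambda\,dy_1dy_2$.
\end{lemma}

\begin{proof}
Let $G_x(\vartheta)$ be a local monomial with kernel $\vartheta$ which consists of
at most three annihilators. Lemma \ref{fermi}(c), followed by (b), gives
\begin{equation}\label{L2}
\int\|G_x(\vartheta)^*f_xB_x\Psi'\|^2dx\leq CN\|\vartheta\|^2+C_\vartheta/N ,
\end{equation}
where $C$ does not depend on $\vartheta$.

For $\vartheta\in\cS(\R^9)$ we use the monomial of the form $c_{y_2}a_{x_2}c_{y_1}$.
Then $G_x(\vartheta)a_x\Psi$ is small. Testing $\Lambda$ with $\zeta(x_1)$ times
the translation invariant function $\vartheta$, and using \eqref{replace}, we find
\begin{equation}\label{rep}
(\vartheta,\Lambda)=\lim_{N\to\infty}\int\la f_xB_x\Psi',G_x(\vartheta)a_x\Psi\ra\,dx .
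\end{equation}

\emph{Step 1.} Write $G_x(\vartheta)a_x$ as an integral over $s$ of
$a_{x+s}a_x$ times a monomial with two spin-down annihilators and kernel
$\pm\vartheta(\cdot,s,\cdot)$. We have
$\iint w(s)\|a_{x+s}a_x\Psi\|^2dx\,ds\lesssim1/N$. Cauchy-Schwarz and \eqref{L2},
applied for each $s$, give $|(\vartheta,\Lambda)|\leq C\|w(s)^{-1/2}\vartheta\|$.
Thus $w^{1/2}\Lambda\in L^2$. In particular $v\in L^2(w\,ds)$, and $v$ is even by
antisymmetry.

\emph{Step 2.} Let $\nu_i$ be the sum of the two projectors onto $\eta_{x_i}$
which act in $y_1$ and in $y_2$. On antisymmetric functions, $\nu_i$ is the
projector $n_{x_i}$. Since $[G_x(\vartheta),n_x]=G_x(\nu_1\vartheta)$,
\[
G_x((1-\nu_1)\vartheta)\,a_x=G_x(\vartheta)\,e_x+n_x\,G_x(\vartheta)\,a_x .
\]
Insert this into \eqref{rep}. By \eqref{L2} and the smallness of $e_x\Psi$, the
first term contributes at most $C\|\vartheta\|$. The second contributes nothing,
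because both $c(\eta_x)B_x\Psi'$ and $G_x(\vartheta)a_x\Psi$ are small. Hence
$(1-\nu_1)\Lambda\in L^2$. By antisymmetry $(1-\nu_2)\Lambda\in L^2$, and so
$\Lambda-\nu_1\nu_2\Lambda\in L^2$. Now
\[
n_{x_1}n_{x_2}=\la\eta_{x_1},\eta_{x_2}\ra\,c(\eta_{x_1})^*c(\eta_{x_2})
+c(\eta_{x_1})^*c(\eta_{x_2})^*c(\eta_{x_2})c(\eta_{x_1}).
\]
The first term maps $\Lambda$ into $L^2$ by Step 1, since the overlap decays
exponentially in $s$. The second maps $\Lambda$ to $v\Phi$. Thus
$\Lambda-v\Phi\in L^2$.

\emph{Step 3.} For $k\in\cS(\R^3)$ let $G_x=\int k(s)b_{x+s}\,ds$. Its kernel has
norm $\|k\|$. As in \eqref{rep}, and by translation invariance,
\[
\int k(s)\big(v(s-h)-v(s)\big)ds
=\lim_{N\to\infty}\int\la f_xB_x\Psi',G_x(b_{x+h}-b_x)\Psi\ra\,dx .
\]
By \eqref{L2} and \eqref{transl}, the right hand side is at most
$C\la h\ra\|k\|$ in absolute value.
\end{proof}

\subsection{The interaction term}

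Let $\lambda$ be the number given by Lemma \ref{scatt}. For $R\geq1$ define
\[
b^R=\zeta_R*b,\qquad T_R=\int\bar f_z\,a_z^*a_z\,b^R_z\,dz .
\]

\begin{lemma}\label{limits}
Along the chosen subsequence,
\[
\lim_{N\to\infty}\la\Psi',S(f)\Psi\ra=4\pi\fa\,\lambda,\qquad
\lim_{R\to\infty}\lim_{N\to\infty}\la\Psi',T_R\Psi\ra=\lambda .
\]
\end{lemma}

\begin{proof}
We first show that, for $\theta\in\cS(\R^6)$,
\begin{equation}\label{general}
\int\bar f_z\la\psi_\sigma(z)\Psi',\psi_\sigma(z)A_z(\theta)\Psi\ra\,dz
\longrightarrow\big(\eta(x_2-y_2)\,\theta(x_1-z_\sigma,y_1-z_\sigma),\Lambda\big),
\end{equation}
where $z_\uparrow=x_2$ and $z_\downarrow=y_2$. By Lemma \ref{fermi}(b), the family
$\psi_\sigma(z)A_z(\theta)\Psi$ is small. It stays small if $\psi_\sigma(z)$ is
replaced by $b_z$ or $e_z$ (for spin up), or by $\tilde b_z$ or $\tilde e_z$ (for
spin down). Insert \eqref{split}. The terms with $e$ and $\tilde e$ are $O(1/N)$.
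In the others, \eqref{replace} allows us to replace the left entry by
$\int\zeta(z-z')f_{z'}b_{z'}\Psi'\,dz'$. The result is $\Lambda_N$ evaluated at
the Schwartz kernel
$\zeta(z_\sigma)\eta(x_2-y_2)\theta(x_1-z_\sigma,y_1-z_\sigma)$. This proves
\eqref{general}.

In $S(f)$, multiply $U$ by a smooth cutoff which equals one on $|x|\leq L$. The
proof of \eqref{CS} shows that the error is at most $C(\int_{|x|>L}w)^{1/2}$,
uniformly in $N$. For fixed $L$, the same bound shows that replacing $f(X/N)$ by
$f(z/N)$ costs $O(1/N)$. Apply \eqref{general} to both spins. The limit is
$(I\,\eta\otimes\eta,\Lambda)$ with the truncated $U$. By \eqref{theta0} and
$w^{1/2}\Lambda\in L^2$, we can let $L\to\infty$. Lemma \ref{scatt} then gives the
first claim.

For $T_R$, \eqref{general} gives the limit $\int\zeta_Rv$. This tends to $\lambda$
because $v-\lambda\in L^2+L^6$.
\end{proof}

\subsection{Smearing out the interaction}\label{secsmear}

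It remains to pass from a microscopic radius $R$ to the macroscopic radius
$\eps N$. As in \cite{JLP}, we write the difference of two smearings as a
derivative, which the energy controls.

\begin{lemma}\label{smear}
For $R\geq1$ and $0<\eps<1$,
\[
\limsup_{N\to\infty}|\la\Psi',(T_R-Q_\eps(f))\Psi\ra|
\leq C_{f,M}\,(R^{-1/2}+\eps^{1/2}).
\]
\end{lemma}

\begin{proof}
The constants in this proof do not depend on $R$ or $\eps$. By \eqref{transl},
\begin{equation}\label{bR}
\int\|(b_x-b^R_x)\Psi\|^2dx\lesssim R^2/N,\qquad
\int\|\nabla b^1_x\Psi\|^2dx\lesssim1/N,
\end{equation}
and the same holds for $\Psi'$. We claim that
\begin{equation}\label{pairs}
\iint_{|x-x'|<R}\|a_xa_{x'}\Psi'\|^2dx\,dx'\lesssim R^2 .
\end{equation}
Indeed, by \eqref{split},
\[
\|a_xa_{x'}\Psi'\|\leq\|a_xe_{x'}\Psi'\|+\|a_x(b_{x'}-b^1_{x'})\Psi'\|
+\|a_xb^1_{x'}\Psi'\| .
\]
Since $\int\|a_x\Xi\|^2dx\leq2N\|\Xi\|^2$, the first two terms contribute $O(1)$.
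For the third, Hardy's inequality in $x'$ gives the bound
$4R^2\iint\|a_x\nabla b^1_{x'}\Psi'\|^2dx\,dx'\lesssim R^2$.

For $R\leq R'\leq2R$ we have
\[
b^R-b^{R'}=\zeta_R*(b-b^{R'})-\zeta_{R'}*(b-b^R).
\]
The first term contributes $\int F(z)(b_z-b_z^{R'})\,dz$ to $T_R-T_{R'}$, where
$F(z)=\sum_i\bar f_{x_i}\zeta_R(x_i-z)$ is a multiplication operator. Separating
diagonal and off-diagonal terms and using \eqref{pairs}, we get
$\int\|F(z)^*\Psi'\|^2dz\lesssim R^{-3}(N+R^2)$. The second term is similar. With
\eqref{bR},
\[
|\la\Psi',(T_R-T_{R'})\Psi\ra|\lesssim(1/R+R/N)^{1/2}.
\]
Summing over dyadic scales gives
$|\la\Psi',(T_R-T_{\eps N})\Psi\ra|\lesssim R^{-1/2}+\eps^{1/2}$.

By Lemma \ref{fermi}(a), $\|b_z^{\eps N}\|\lesssim N^{-1}\eps^{-3/2}$ on vectors
with at most $2N$ spin-up particles. Replacing $a_z^*a_z$ by $b_z^*b_z$ in
$T_{\eps N}$ therefore costs $O(N^{-1}\eps^{-3/2})$. Next replace $b_z^*$ and
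$b_z$ by their averages at scale $\eps^2N$. By \eqref{bR}, this costs at most
\[
C\,N^{1/2}\cdot N^{-1}\eps^{-3/2}\cdot\eps^2N^{1/2}=C\eps^{1/2}.
\]
Finally, $b^{\eps N}_{Nx}=N^{-1}\beta'(\zeta_{\eps,x})$. After the substitution
$z=Nx$ we obtain $Q_\eps(f)$ with $\beta'$ in place of $\beta$. By
\eqref{betabounds}, the difference vanishes as $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Choose a subsequence and unit vectors $\Psi,\Psi'$ which realize the upper limit
in the Proposition. Pass to a further subsequence with $\Lambda_N\to\Lambda$.
Apply Lemmas \ref{limits} and \ref{smear} and let $R\to\infty$.
\end{proof}

\subsection{Energy estimates}\label{secen}

\begin{proof}[Proof of Lemma \ref{energy}]
The operator $h=-\Delta+V/2$ has the simple lowest eigenvalue $-E/2$, with
eigenfunction $\eta$. Choose $0<\gamma\leq E/4$ such that $h\geq-E/2+2\gamma$ on
the orthogonal complement of $\eta$. Put $\mu=E/2-\gamma\geq\gamma$. On $\cH_n$ we
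have $K^0=K^\downarrow+K^\uparrow$, where
\[
K^\downarrow=\dG_\downarrow\Big(-\Delta+\tfrac12\sum_iV(\cdot-x_i)+\mu\Big)+\gamma n
\]
and $K^\uparrow$ is obtained by exchanging the spins. For fixed $x_1,\dots,x_n$,
the operator $K^\downarrow$ describes free fermions in $n$ wells. Let $P_i$ be the
projector onto $\eta_{x_i}$, let $1_i$ be the indicator function of the unit ball
around $x_i$, and set
\[
J_i=1-n_{x_i}+\dG_\downarrow\big((1-P_i)1_i(1-P_i)\big).
\]
We claim that, for some $c>0$,
\begin{equation}\label{claim}
K^\downarrow\geq c\sum_iJ_i-C\cW .
\end{equation}
The expectation of $\sum_iJ_i$ equals
\[
\int\|e_x\Psi\|^2dx+\iint_{|x-y|<1}\|(c_ya_x-\eta(x-y)b_x)\Psi\|^2dx\,dy .
\]
The analogue of \eqref{claim} for $K^\uparrow$ controls the same expression with
$\tilde e_y$ and $\tilde b_y$. Since $\eta$ is bounded below on the unit ball, the
Lemma follows from these two bounds.

To prove \eqref{claim}, let $V$ be supported in $|x|\leq R_0$, with $R_0\geq1$.
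Let $d_i=\min_{k\neq i}|x_i-x_k|$, and call $i$ isolated if $d_i\geq R$. The number
$R\geq4R_0$ will be chosen large, depending only on $V$.

\paragraph{Particles which are not isolated.}
Let $m_i$ be the number of spin-down particles within distance $R_0$ of $x_i$.
Both $J_i$ and the absolute value of the potential energy of the $i$th well are at
most $C(1+m_i)$. Here we use $(1-P_i)1_i(1-P_i)\leq2\cdot1_i+2P_i$ and
$\dG_\downarrow(P_i)\leq1$.

Divide $\R^3$ into unit cubes $Q$. Let $k_Q$ be the number of spin-up particles in
$Q$ which are not isolated, and $l_Q$ the number of spin-down particles within
distance $R_0$ of $Q$. Then
\[
\sum_{i\text{ not isolated}}(1+m_i)\leq\sum_Qk_Q(1+l_Q)
\leq\sum_Q\big(3k_Q+k_Q(k_Q-1)+l_Q(l_Q-1)\big)\leq C_R\cW .
\]
So these wells and these $J_i$ can be removed from \eqref{claim}.

\paragraph{Isolated particles.}
Choose a smooth partition of unity $\chi_0^2+\sum_i\chi_i^2=1$, with $i$ running
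over the isolated particles. We require that $\chi_i=1$ for $|y-x_i|\leq d_i/4$,
that $\chi_i=0$ for $|y-x_i|\geq d_i/2$, and that all gradients are at most
$C/d_i$ on the annulus $\mathcal A_i$ in between. This is possible because the
balls of radius $d_i/2$ are disjoint. (For $n=1$ take $\chi_1=1$.)

The IMS localization error is at most $C\sum_id_i^{-2}1_{\mathcal A_i}$. On the
support of $\chi_0$ there is no potential, and the error is absorbed by $\mu$ for
$R$ large. On the support of $\chi_i$ only the $i$th well is present. We have
\[
-\Delta+\tfrac12V(\cdot-x_i)+\mu\geq-\gamma P_i+\gamma(1-P_i),\qquad
1_{\mathcal A_i}\leq2(1-P_i)+Ce^{-cd_i}P_i ,
\]
where the second inequality uses the exponential decay of $\eta$. For $R$ large it
follows that
\[
-\Delta+\tfrac12\sum_{i\text{ isolated}}V(\cdot-x_i)+\mu
\geq\sum_{i\text{ isolated}}\chi_i\Big(\frac\gamma2(1-P_i)
-(\gamma+Ce^{-cd_i})P_i\Big)\chi_i .
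\]
We now take second quantizations. The Fermi fields are bounded and
$\|(1-\chi_i)\eta_{x_i}\|\leq Ce^{-cd_i}$. Therefore
\[
\dG_\downarrow(\chi_iP_i\chi_i)\leq n_{x_i}+Ce^{-cd_i}.
\]
Since $1_i\chi_i=1_i$, we also have
$1_i(1-P_i)=1_i(1-P_i)\chi_i+1_iP_i(\chi_i-1)$. This gives
\[
\dG_\downarrow\big((1-P_i)1_i(1-P_i)\big)
\leq2\,\dG_\downarrow\big(\chi_i(1-P_i)\chi_i\big)+Ce^{-cd_i}.
\]
Adding the term $\gamma n$, we see that each isolated particle contributes at
least $\frac\gamma4J_i-Ce^{-cd_i}$ to $K^\downarrow$. As
$\sum_ie^{-cd_i}\leq C\cW$, this proves \eqref{claim}.
\end{proof}

\end{document}
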